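\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbY}{\mathbb{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{coro}[theo]{Corollary}

\title{The prime geodesic theorem for groups with a contracting element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Margulis asymptotic $e^{hT}/(hT)$, or its arithmetic analogue, for the conjugacy classes of a torsion-free group acting properly on a proper geodesic space, with a contracting element and purely exponential growth. No curvature bound and no compactness are required. We deduce exact counting results for arbitrary Riemannian metrics on closed manifolds with hyperbolic fundamental group, for noncompact rank one $CAT(0)$ spaces, and for word metrics. In this generality, at best the order of magnitude was known.
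\footnote{Keywords: closed geodesics, counting, contracting element, stable length, nonpositive curvature.}
\footnote{MSC Classification 20F65, 20F67, 37C35, 37D40, 53C22.}
\end{abstract}

\section{Introduction}

On a closed negatively curved manifold with volume entropy $h$, the number of primitive closed geodesics of length at most $T$ is asymptotic to $e^{hT}/(hT)$. This theorem of Margulis \cite{Mar} has been extended to many geometries: geometrically finite quotients of $CAT(-1)$ spaces \cite{Rob}, moduli spaces \cite{EM}, compact rank one locally $CAT(0)$ spaces \cite{Ricks}, surfaces without conjugate points \cite{CKW}, Hilbert geometries \cite{BZ}. These proofs go through the mixing of a geodesic flow, and use that typical asymptotic geodesics get arbitrarily close to each other.

This last property can fail for a word metric, or for a general Riemannian metric, even when the group is hyperbolic. The natural assumption in such situations is the existence of one \emph{contracting element}. It holds for instance for relatively hyperbolic groups, rank one $CAT(0)$ groups and mapping class groups. The known counting results are then only valid up to multiplicative constants. The order of magnitude $e^{hT}/T$ is due to Coornaert--Knieper \cite{CK} and Antol\'in--Ciobanu \cite{AC} for hyperbolic groups, and to Gekhtman--Yang \cite{GY} for statistically convex-cocompact actions with a contracting element.

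\medskip

In this note, we obtain the exact asymptotic in this coarse setting. We start from an idea of Schapira and Tapie \cite{ST}, who counted the closed geodesics meeting a compact set on any negatively curved manifold with finite and mixing Bowen--Margulis measure. They observed that a single convergent series, indexed by the excursions outside the compact set \cite{PS}, controls both the closed geodesics which miss this set and the time which the other ones spend far from it. We apply this idea to the excursions between long passages along the axis of a contracting element.

\medskip

Let us fix the notations. A group $\Gamma$ acts properly by isometries on a proper geodesic metric space $X$, with origin $o$. We write $|\gamma|=d(o,\gamma o)$, and
$$
\ell(\gamma)=\lim_{n\to\infty}\frac{|\gamma^n|}{n}
$$
is the \emph{stable length} of $\gamma$. In nonpositive curvature, it is the length of the associated closed geodesics. An element $g$ is \emph{contracting} if $n\mapsto g^no$ is a quasi-isometric embedding of $\bbZ$, and the balls disjoint from $\langle g\rangle o$ have nearest point projections on $\langle g\rangle o$ of uniformly bounded diameter. The action has \emph{purely exponential growth}, with exponent $h$, if there is $C$ such that
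\begin{equation}\label{eq:peg}
C^{-1}e^{hT}\le \#\{\gamma\in\Gamma,\ |\gamma|\le T\}\le Ce^{hT}\qquad\mbox{for all } T\ge 0 .
\end{equation}
In presence of a contracting element, this holds for all nonelementary cocompact or statistically convex-cocompact actions \cite{Yang}. In negative curvature, it amounts to the finiteness of the Bowen--Margulis measure \cite{Rob}.

An element is \emph{primitive} if it is not a proper power. We denote by $\cP'_D(T)$ the set of primitive conjugacy classes of stable length at most $T$ which contain an element $\gamma$ with $|\gamma|\le \ell(\gamma)+D$. This condition is the metric way of saying that the closed geodesic meets a fixed ball.

\begin{theo}\label{theo:main}
Let $\Gamma$ be a torsion-free, noncyclic group acting properly by isometries on a proper geodesic metric space $X$. Assume that the action has a contracting element and purely exponential growth with exponent $h$. Then there is $\tau\ge0$ such that the following holds for every large enough $D$.
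\begin{enumerate}
\item If $\tau=0$, then
\begin{equation}\label{eq:pgt}
\#\cP'_D(T)\sim\frac{e^{hT}}{hT}\qquad\mbox{when } T\to+\infty .
\end{equation}
\item If $\tau>0$, then for each $\vartheta\in(0,1)$,
\begin{equation}\label{eq:pgt-arith}
\#\cP'_D\big((n+\vartheta)\tau\big)\sim\frac{e^{h\tau n}}{(1-e^{-h\tau})\,n}\qquad\mbox{when } n\to+\infty .
\end{equation}
In this case, every contracting element $g$ satisfies $\ell(g)\in\tau\mathbb{Q}$. If moreover $d(x,g^ky)-k\ell(g)$ converges as $k\to+\infty$ for all $x,y\in X$, then $\ell(g)\in\tau\bbZ$.
\end{enumerate}
\end{theo}

In particular, \eqref{eq:pgt} holds as soon as two contracting elements have incommensurable stable lengths. The first corollary makes no assumption on the curvature, the conjugate points or the dimension.

\begin{coro}\label{coro:riem}
Let $M$ be a closed Riemannian manifold with volume entropy $h$, whose fundamental group is torsion-free, Gromov-hyperbolic and not cyclic. The number of primitive free homotopy classes of stable length at most $T$ satisfies \eqref{eq:pgt} or \eqref{eq:pgt-arith}. It satisfies \eqref{eq:pgt} if two nontrivial classes have incommensurable stable lengths.
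\end{coro}

The second one concerns nonpositive curvature, without compactness.

\begin{coro}\label{coro:cat0}
Let $\Gamma$ be a torsion-free, noncyclic group acting properly on a proper $CAT(0)$ space $X$, with purely exponential growth. Assume that $\Gamma$ has rank one elements, whose translation lengths generate a dense subgroup of $\bbR$. For every large enough compact set $W\subset X/\Gamma$, the number of primitive classes represented by a closed geodesic of length at most $T$ which meets $W$ is asymptotic to $e^{hT}/(hT)$.
\end{coro}

By Link's orbit counting theorem \cite{Link}, the growth assumption is satisfied when $X$ is geodesically complete (a Hadamard manifold, for instance) and the Bowen--Margulis measure is finite. The last corollary is discrete.

\begin{coro}\label{coro:cayley}
Let $X$ be the Cayley graph of a torsion-free, noncyclic group with respect to a finite generating set, and assume that there is a contracting element. Then $\tau$ is a positive rational number and, for $D$ large, the number of classes in $\cP'_D(\tau n)$ of stable length exactly $\tau n$ is asymptotic to $e^{h\tau n}/n$.
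\end{coro}

This applies to every finite generating set of a torsion-free nonelementary relatively hyperbolic group.

\medskip

To our knowledge, the closest earlier results are \cite{GY}, where the constant is not determined, \cite{Ricks}, where the space is compact and geodesically complete, and \cite{ST}, where the curvature is negative. The ergodic theory of the Bowen--Margulis measure has been developed for groups with a contracting element in \cite{Cou}, and for noncompact nonpositively curved manifolds in \cite{Link,LL}. We use neither this measure nor a geodesic flow.

Besides the idea of \cite{ST}, the proof has three ingredients. The standard paths of Bestvina--Bromberg--Fujiwara--Sisto \cite{BBFS} code almost all conjugacy classes, exactly once, by cyclic words in a free semigroup. The length of a word is additive only up to a bounded error, which is too coarse for \eqref{eq:pgt}. We make this error arbitrarily small by cutting words at suitable subwords, found in the minimal ideal of a compact semigroup of $(\min,+)$ kernels; related ideas appear for products of $(\max,+)$ matrices in \cite{Mai,Mer}. Cutting closed geodesics in two then yields a convolution equation for the counting measure, which replaces mixing.

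\medskip

The restriction to $\cP'_D$ cannot be avoided, since parabolic or distorted elements can provide infinitely many classes of stable length zero. Assumption \eqref{eq:peg} cannot be removed either: when the Bowen--Margulis measure is infinite, other asymptotics occur \cite{Vid}.


\section{Contracting elements and their excursions}

The assumptions of Theorem \ref{theo:main} are in force in this section and the next one. Note that $h>0$, since $\Gamma$ is infinite.

\subsection{Projections}

A contracting element lies in a maximal virtually cyclic subgroup $E$. As $\Gamma$ is torsion-free, $E$ is infinite cyclic. Let $f$ be a generator, and $\bbY=\Gamma/E$. Each coset $Y\in\bbY$ is ordered like $\bbZ$: for $y,y'\in Y$, we write $y'-y=n$ when $y'=yf^n$.

For $x\in X$, let $\pi_Y(x)$ be the first of the points of $Yo$ nearest to $x$. Set $d_Y(x,y)=d(\pi_Yx,\pi_Yy)$, and $d_Y(Z,Z')=\diam\pi_Y(Zo\cup Z'o)$ for $Z,Z'\in\bbY\setminus\{Y\}$. The following properties are standard, see \cite{ACT,BBF,Yang}.

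\begin{lemm}\label{lemm:contr}
There is an integer $C_0\ge1$ such that:
\begin{itemize}
\item[(C1)] $d_Y(x,y)\le d(x,y)+C_0$;
\item[(C2)] if $d_Y(x,y)>C_0$, every geodesic from $x$ to $y$ passes within $C_0$ of $\pi_Yx$, of $\pi_Yy$, and of each point of $Yo$ between them;
\item[(C3)] if $Y\ne Z$, then $\diam\pi_Y(Zo)\le C_0$, and every $x\in X$ satisfies $d(\pi_Yx,\pi_Y(Zo))\le C_0$ or $d(\pi_Zx,\pi_Z(Yo))\le C_0$;
\item[(C4)] given $Z$ and $Z'$, only finitely many $Y$ satisfy $d_Y(Z,Z')>C_0$.
\end{itemize}
\end{lemm}

Properties (C3) and (C4) contain the projection axioms of \cite{BBF}. By \cite[Theorem 4.1]{BBFS}, there is therefore a $\Gamma$-equivariant family of symmetric functions $d'_Y$, at uniformly bounded distance from the $d_Y$, such that
\begin{equation}\label{eq:strong}
d'_Z(Y,\cdot)=d'_Z(Z',\cdot)\quad\mbox{whenever $d'_Y(Z,Z')$ exceeds a fixed constant.}
\end{equation}
We use this result in the following form.

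\begin{lemm}\label{lemm:rho}
There are $\theta>0$ and a $\Gamma$-equivariant family of elements $\rho_Y(Z)\in Y$, defined for $Z\neq Y$, with the following properties, up to increasing $C_0$. Set $\angle_Y(Z,Z')=|\rho_Y(Z')-\rho_Y(Z)|$.
\begin{itemize}
\item[(R1)] If $\angle_Y(Z,Z')>\theta$, then $Z\ne Z'$ and $\rho_Z(Y)=\rho_Z(Z')$.
\item[(R2)] Given $Z$ and $Z'$, only finitely many $Y$ satisfy $\angle_Y(Z,Z')>\theta$.
\item[(R3)] For $Y\ne Z$, the inequality $d(\pi_Yx,\rho_Y(Z)o)\le C_0$ holds for all $x\in Zo$. It also holds for all $x\in X$ such that $d(\pi_Zx,\rho_Z(Y)o)>C_0$.
\end{itemize}
\end{lemm}

\begin{proof}
Fix $b\notin E$. For $y\in Y$, the set $\pi_Y(ybEo)$ is at bounded distance from $yo$. Hence, for $C$ large, the set of $y\in Y$ such that $d'_Y(Z,ybE)\le C$ is nonempty, and its image in $X$ is uniformly close to $\pi_Y(Zo)$. Let $\rho_Y(Z)$ be its first element. It depends on $Z$ only through the function $d'_Y(Z,\cdot)$, so that \eqref{eq:strong} gives (R1). Properties (R2) and (R3) follow from (C4) and (C3).
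\end{proof}

We call $a\in\Gamma\setminus E$ \emph{reduced} if $\rho_E(aE)=1$ and $\rho_{aE}(E)=a$. For $Y\neq Z$, the element $\rho_Y(Z)^{-1}\rho_Z(Y)$ is reduced. Every $\gamma\notin E$ is written uniquely as $f^iaf^j$ with $a$ reduced, and then
\begin{equation}\label{eq:reduced}
|f^iaf^j|\ge|f^i|+|a|+|f^j|-8C_0 .
\end{equation}
Indeed, $\gamma o$ projects on $Eo$ within $C_0$ of $f^io$. So $|\gamma|\ge|f^i|+|af^j|-4C_0$, by (C2) if $|f^i|>2C_0$ and by the triangle inequality otherwise. The same argument applies to $f^{-j}a^{-1}$.

\subsection{A free semigroup}

An integer $K\ge2\theta$ is \emph{admissible} if $|f^n|\ge17C_0$ for all $|n|>K$. Fix such an integer. A \emph{chain} is a finite or bi-infinite sequence $(Y_i)$ in $\bbY$, whose consecutive terms are distinct, such that $\angle_{Y_i}(Y_{i-1},Y_{i+1})>K$ at each inner term. It is \emph{saturated} if there are no $Y$ and $i$ with $\angle_Y(Y_i,Y_{i+1})>K$. Saturated chains are the standard paths of \cite{BBFS}; we include the proof of the properties that we need.

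\begin{lemm}\label{lemm:chain}
The terms of a chain are distinct, and $\rho_{Y_i}(Y_j)$ equals $\rho_{Y_i}(Y_{i+1})$ if $j>i$ and $\rho_{Y_i}(Y_{i-1})$ if $j<i$. Two distinct cosets $Z,Z'$ are the ends of a unique saturated chain. Its inner terms are the cosets $Y$ such that $\angle_Y(Z,Z')>K$.
\end{lemm}

\begin{proof}
Let $j\ge i+2$. By induction on $j-i$, we have $\angle_{Y_{i+1}}(Y_i,Y_j)=\angle_{Y_{i+1}}(Y_i,Y_{i+2})>K$, and (R1) gives the first assertion. The case $j<i$ is symmetric.

If $\angle_Y(Y_i,Y_{i+1})>K$, then by (R1) we get a new chain by inserting $Y$ between $Y_i$ and $Y_{i+1}$. Start from the chain $(Z,Z')$. All inner terms satisfy $\angle_{Y_i}(Z,Z')>K$, so by (R2) the insertions stop at a saturated chain.

Now consider any saturated chain from $Z$ to $Z'$, and a coset $Y$ outside it. At each inner term, one of $\angle_{Y_i}(Z,Y)$ and $\angle_{Y_i}(Y,Z')$ exceeds $\theta$. By (R1), $\rho_Y(Y_i)$ is equal to $\rho_Y(Z)$ or to $\rho_Y(Z')$. Therefore $\angle_Y(Z,Z')=\angle_Y(Y_i,Y_{i+1})\le K$ for some $i$. This determines the inner terms. Their order is determined too, since $Y_j$ comes after $Y_i$ if and only if $\rho_{Y_i}(Y_j)=\rho_{Y_i}(Z')$.
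\end{proof}

An \emph{excursion} is a reduced element $a$ such that the chain $(E,aE)$ is saturated. Define the sets of \emph{words} and of \emph{letters} by
$$
\cW=\{af^n,\ a\mbox{ reduced},\ |n|>K\},\qquad \cS=\{af^n,\ a\mbox{ excursion},\ |n|>K\}.
$$

\begin{prop}\label{prop:free}
The set $\cW$ is a free semigroup with basis $\cS$. Two words are conjugate in $\Gamma$ if and only if they differ by a cyclic permutation of their letters. A word is a proper power in $\Gamma$ if and only if it is a proper power in $\cW$.
\end{prop}

\begin{proof}
Given letters $s_i=a_if^{n_i}$, $1\le i\le k$, set $y_i=s_1\cdots s_i$ and $Y_i=y_iE$, with $y_0=1$. Then
\begin{equation}\label{eq:read}
\rho_{Y_i}(Y_{i+1})=y_i\quad\mbox{and}\quad\rho_{Y_i}(Y_{i-1})=y_if^{-n_i} .
\end{equation}
So $(Y_i)$ is a saturated chain. By Lemma \ref{lemm:chain}, $y_kf^{-n_k}$ is reduced, that is, $y_k\in\cW$. Moreover $y_k$ determines the chain, hence the letters. Conversely, if $af^n\in\cW$, the saturated chain from $E$ to $aE$ defines through \eqref{eq:read} letters whose product is $af^n$. This proves the first assertion.

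Let $w=s_1\cdots s_k$. Extending the letters periodically, we get elements $y_i$ and a saturated chain $(Y_i)_{i\in\bbZ}$ with $wY_i=Y_{i+k}$. Let $Z\in\bbY$. For $j$ close to $-\infty$, (R2) gives $\angle_{Y_{j+1}}(Z,Y_0)\le\theta$. Hence $\angle_{Y_{j+1}}(Y_j,Z)>\theta$, and $\rho_{Y_j}(Z)=\rho_{Y_j}(Y_{j+1})$. Translating by $w^n$, and arguing symmetrically near $+\infty$, we obtain for each $i$
\begin{equation}\label{eq:ends}
\rho_{Y_i}(w^{\pm n}Z)=\rho_{Y_i}(Y_{i\pm1})\quad\mbox{for all large } n .
\end{equation}

Assume that $w=\gamma w'\gamma^{-1}$, where $w'$ is a word with associated sequences $s'_i$, $y_i'$, $Y'_i$. Apply \eqref{eq:ends} to $Z=\gamma Y'_0$. By Lemma \ref{lemm:chain}, all the $Y_i$ belong to the saturated chain $(\gamma Y'_j)$, and appear there in the same order. By symmetry, $\gamma Y'_j=Y_{j+r}$ for some $r$ and all $j$. Then \eqref{eq:read} gives $\gamma y'_j=y_{j+r}$, so that $s'_j=s_{j+r}$. Both words have $k$ letters, since $w$ shifts the chain by $k$. Thus $w'$ is a cyclic permutation of $w$.

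Finally, if $w=\gamma^q$ with $q\ge2$, the above applies with $w'=w$. It gives $qr=k$ and $s_j=s_{j+r}$, so that $w=(s_1\cdots s_r)^q$.
\end{proof}

Set $R=2C_0$, and let $B$ be the closed ball of radius $R$ around $o$.

\begin{lemm}\label{lemm:cut}
For $w,w'\in\cW$ and $x,y\in B$, every geodesic from $x$ to $ww'y$ meets $wB$.
\end{lemm}

\begin{proof}
Write $w=af^n$ and $w'=a'f^{n'}$. We have to show that the geodesics from $w^{-1}x$ to $w'y$ meet $B$. As $\rho_E(w^{-1}E)=f^{-n}$, the point $\pi_E(w^{-1}x)$ is within $4C_0$ of $f^{-n}o$, by (R3) and (C1). The projection of $w'y$ on $w'Eo$ is within $3C_0$ of $w'o$, hence at distance more than $C_0$ from $a'o=\rho_{w'E}(E)o$. By (R3), $\pi_E(w'y)$ is within $C_0$ of $o$. Now (C2) applies.
\end{proof}

It follows that, for all words $w$ and $w'$,
\begin{equation}\label{eq:quasi}
|w|+|w'|-2R\le|ww'|\le|w|+|w'|\quad\mbox{and}\quad|w|-2R\le\ell(w)\le|w| .
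\end{equation}
By \eqref{eq:reduced}, every letter satisfies $|s|\ge4R+1$. So $\ell(s)\ge1$, and appending a letter to a word increases both $|\cdot|$ and $\ell$ by at least $1$.

\subsection{The series of excursions}

Fix a reduced element $a_0$. If $\gamma\notin E$, then $a_0f^{\pm(K+1)}\gamma f^{\pm(K+1)}$ is a word for a suitable choice of the two signs. Since $E$ has linear growth, \eqref{eq:peg} implies that the number of words with $|w|\le t$ is comparable to $e^{ht}$ for large $t$. Hence there is $C$ such that, for all large $t$,
\begin{equation}\label{eq:annuli}
C^{-1}\le\sum_{w\in\cW,\ t<|w|\le t+C}e^{-h|w|}\le C .
\end{equation}
In particular, $P(\alpha)=\sum_{w\in\cW}e^{-\alpha|w|}$ is finite for $\alpha>h$, and tends to $+\infty$ as $\alpha\to h$.

The next statement plays the role that the finiteness criterion of Pit and Schapira \cite{PS} plays in \cite{ST}.

\begin{prop}\label{prop:series}
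For every admissible $K$,
$$
\sum_{s\in\cS}|s|\,e^{-h|s|}<+\infty\qquad\mbox{and}\qquad\sum_{a\ \mathrm{excursion}}|a|\,e^{-h|a|}<+\infty .
$$
\end{prop}

\begin{proof}
Let $\mathcal C$ be a set of words, none of which is a prefix of another. The products $uw$ with $u\in\mathcal C$ and $w\in\cW$ are distinct, so $P(\alpha)\ge P(\alpha)\sum_{u\in\mathcal C}e^{-\alpha|u|}$. Letting $\alpha\to h$, we get $\sum_{u\in\mathcal C}e^{-h|u|}\le1$.

Take for $\mathcal C$ the set of words $ws$, with $w\in\cW$, $s\in\cS$ and $|w|\le t<|ws|$. By \eqref{eq:quasi},
$$
\sum_{s\in\cS}e^{-h|s|}\sum_{t-|s|+2R<|w|\le t}e^{-h|w|}\le1 .
$$
By \eqref{eq:annuli}, for each sufficiently long letter $s$, the inner sum is at least $|s|/(2C^2)$ when $t$ is large. Fatou's lemma gives the convergence of the first series. The second one follows by considering the letters $af^{K+1}$.
\end{proof}

\subsection{Typical words}

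We call $e^{-h\ell(w)}$ the \emph{weight} of the word $w$. Given $m\in\cW$, denote by $N_m(w,L)$ the number of factorizations $w=yz$ with $y\in\cW$, $z\in m\cW$ and $\ell(y)\le L$. Note that $N_m(w,L)\le L$.

\begin{lemm}\label{lemm:lln}
For each $m\in\cW$ there is $\lambda_m>0$ with the following property. Let $\eta>0$. The total weight of the words $w$ such that $\ell(w)\in[t,t+1]$ and
$$
|N_m(w,L)-\lambda_mL|>\eta L\quad\mbox{for some } L\in[L_0,\ell(w)]
$$
tends to $0$ when $L_0\to+\infty$, uniformly in $t$.
\end{lemm}

\begin{proof}
We follow Patterson's construction. Along a sequence $\alpha\downarrow h$, the limit
$$
\nu[u]=\lim P(\alpha)^{-1}\sum_{w\in\cW}e^{-\alpha|uw|}
$$
exists for every word $u$, and it is comparable to $e^{-h|u|}$ by \eqref{eq:quasi}. As $\sum_{s\in\cS}e^{-h|s|}$ converges and $P(\alpha)\to+\infty$, dominated convergence gives $\sum_s\nu[s]=1$ and $\sum_s\nu[us]=\nu[u]$. So these numbers are the masses of the cylinders for a probability measure $\nu$ on $\cS^{\mathbb N}$, and $\nu[uv]$ is comparable to $\nu[u]\nu[v]$.

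The images of $\nu$ by the iterates of the shift thus have densities bounded above and below. A weak limit of their Ces\`aro averages is a shift-invariant probability measure $\mu$, comparable to $\nu$. If $F$ is an invariant set, then $\mu([u]\cap F)\ge C^{-1}\mu[u]\mu(F)$ for all $u$. So $\mu$ is ergodic.

By Proposition \ref{prop:series}, the length of the first letter is $\mu$-integrable. By Kingman's theorem, $\ell(\omega_1\cdots\omega_n)/n$ converges for $\mu$-almost every $\omega$ to a constant $\bar\ell\in[1,+\infty)$. Let $N_m(\omega,L)$ be the number of prefixes $y$ of $\omega$ which are followed by $m$ and satisfy $\ell(y)\le L$. By Birkhoff's theorem, $N_m(\omega,L)/L$ converges almost surely to $\lambda_m=\mu[m]/\bar\ell$.

If $\omega\in[w]$ and $L\le\ell(w)$, then $|N_m(\omega,L)-N_m(w,L)|$ is bounded in terms of $m$. For large $L_0$, the cylinders of the words in the statement are therefore contained in the set of $\omega$ such that $|N_m(\omega,L)-\lambda_mL|>\eta L/2$ for some $L\ge L_0$. The measure of this set tends to $0$. To conclude, observe that $\mu[w]$ is comparable to the weight of $w$, and that each $\omega$ has at most two prefixes with stable length in $[t,t+1]$.
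\end{proof}


\section{Counting conjugacy classes}

\subsection{A counting statement on annuli}

A \emph{cycle} is a primitive word up to cyclic permutation. By Proposition \ref{prop:free}, cycles are identified with certain primitive conjugacy classes of $\Gamma$. Consider the measure
$$
\Psi=\sum_{p\ \mathrm{cycle}}\ell(p)\,e^{-h\ell(p)}\,\delta_{\ell(p)}
$$
on $[1,+\infty)$. Let $\Lambda_0$ be the Lebesgue measure on $\bbR$, and $\Lambda_\tau=\tau\sum_{n\in\bbZ}\delta_{n\tau}$ for $\tau>0$. Theorem \ref{theo:main} will be deduced from the following result.

\begin{theo}\label{theo:annuli}
There is $\tau\ge0$ such that $\Psi*\kappa(t)-\Lambda_\tau*\kappa(t)\to0$ when $t\to+\infty$, for every $\kappa\in C_c(\bbR)$.
\end{theo}

Paragraphs \ref{par:miss} and \ref{par:tight} contain the two consequences of Proposition \ref{prop:series}, which correspond to the two steps of \cite{ST}. The first one says that almost all classes are cycles. The second one says that long letters make up a small part of the length of cycles. In Paragraph \ref{par:add}, we show that $\Psi$ satisfies a convolution equation, which is solved in Paragraph \ref{par:concl}.

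\subsection{Classes which are not cycles}\label{par:miss}

\begin{prop}\label{prop:miss}
For $D\ge2R$, the set $\cP'_D(T)$ contains all cycles of stable length at most $T$, and it has $o(e^{hT}/T)$ other elements.
\end{prop}

\begin{proof}
The first assertion follows from \eqref{eq:quasi}. Let $\mathcal B$ be the set of $\gamma\in\Gamma$ such that $|\gamma|\le\ell(\gamma)+D$, and which are conjugate neither to a word nor to an element of $E$. It is enough to prove that
\begin{equation}\label{eq:bad}
\sum_{\gamma\in\mathcal B}|\gamma|\,e^{-h|\gamma|}<+\infty .
\end{equation}
Indeed, the number of $\gamma\in\mathcal B$ with $T/2\le|\gamma|\le T+D$ is then $o(e^{hT}/T)$, and there are $O(e^{hT/2})$ shorter ones.

Choose an admissible $K'$ such that $|f^n|>6C_0+\max_{|j|\le K}|f^j|$ for $|n|>K'$. Let $\gamma\in\mathcal B$, and let $Y_0,\dots,Y_k$ be the saturated chain from $E$ to $\gamma E$ for the threshold $K'$. Set $y_i^\pm=\rho_{Y_i}(Y_{i\pm1})$, with the convention $y_0^-=1$ and $y_k^+=\gamma$. Let $D'=D+6C_0$. We claim that each index $i$ satisfies
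\begin{equation}\label{eq:earlylate}
|y_i^-|\le D'\quad\mbox{or}\quad d(y_i^+o,\gamma o)\le D' .
\end{equation}

Assume that both inequalities fail, so that $0<i<k$. Write $Y=Y_i$ and $z^\pm=y_i^\pm o$. By (R3), $\pi_Y(o)$ and $\pi_Y(\gamma o)$ are within $C_0$ of $z^-$ and $z^+$ respectively. By (C2),
$$
d(o,z^\pm)+d(z^\pm,\gamma o)\le|\gamma|+4C_0 .
$$
Suppose that $d_Y(\gamma o,\gamma z^-)>C_0$. Then (C2) also gives $d(\gamma o,z^+)+d(z^+,\gamma z^-)\le d(o,z^-)+4C_0$, whence
$$
|\gamma^2|\le d(o,z^+)+d(z^+,\gamma z^-)+d(z^-,\gamma o)\le2|\gamma|+12C_0-2d(z^+,\gamma o)<2|\gamma|-2D .
$$
This contradicts $|\gamma^2|\ge2\ell(\gamma)$. So $d_Y(\gamma o,\gamma z^-)\le C_0$.

Now $\gamma Y\ne Y$, because $\gamma$ is not conjugate into $E$, and $\gamma z^-\in\gamma Yo$. By (R3), $\rho_Y(\gamma Y)o$ is within $3C_0$ of $z^+$. Symmetrically, $\rho_Y(\gamma^{-1}Y)o$ is within $3C_0$ of $z^-$. By the choice of $K'$, we get $\angle_Y(\gamma^{-1}Y,\gamma Y)>K$. With $y=\rho_Y(\gamma Y)$, this says exactly that $y^{-1}\gamma y$ is a word. This contradiction proves the claim.

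Let $i$ be the largest index less than $k$ such that $|y_i^-|\le D'$. Then $i+1$ satisfies the second inequality in \eqref{eq:earlylate}. Therefore
$$
\gamma=\gamma_1\,f^{n}af^{n'}\,\gamma_2,\qquad|\gamma_1|,|\gamma_2|\le D',
$$
where $a=(y_i^+)^{-1}y_{i+1}^-$ is an excursion for the threshold $K'$. There are finitely many choices for $\gamma_1$ and $\gamma_2$, and $|f^n|$ grows linearly. So \eqref{eq:bad} follows from \eqref{eq:reduced} and Proposition \ref{prop:series}.
\end{proof}

\subsection{Tightness}\label{par:tight}

Our estimates concern words, whereas $\Psi$ counts cycles with their length. A cycle made of a few very long letters is represented by few words, so the comparison requires an argument.

\begin{prop}\label{prop:tight}
There is $C$ such that the following holds for all $t$ and $r$. Let $\mathcal A$ be a set of cycles with stable length in $[t,t+1]$, and $\hat{\mathcal A}$ the set of words which represent them. Then
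$$
\sum_{p\in\mathcal A}\ell(p)\,e^{-h\ell(p)}\le r\sum_{w\in\hat{\mathcal A}}e^{-h\ell(w)}+C\sum_{s\in\cS,\ |s|>r}|s|\,e^{-h|s|} .
$$
\end{prop}

\begin{proof}
The cyclic permutations of a primitive word $s_1\cdots s_k$ are distinct, and its stable length is at most $\sum|s_i|$. So the left hand side is at most $\sum_{w\in\hat{\mathcal A}}|s(w)|e^{-h\ell(w)}$, where $s(w)$ is the first letter of $w$. The words with $|s(w)|\le r$ give the first term. By \eqref{eq:peg} and \eqref{eq:quasi}, at most $Ce^{h(t-|s|)}$ words of $\hat{\mathcal A}$ begin with a given letter $s$, which gives the second term.
\end{proof}

The nonprimitive words with stable length in $[t,t+1]$ have total weight $O(te^{-ht/2})$. A cycle $p$ is represented by at most $\ell(p)$ words. With \eqref{eq:annuli} and Proposition \ref{prop:tight}, this shows that
\begin{equation}\label{eq:cheb}
\sup_t\Psi[t,t+1]<+\infty\qquad\mbox{and}\qquad\liminf_{T\to+\infty}\frac{\Psi[0,T]}{T}>0 .
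\end{equation}
For $m\in\cW$, set
$$
\Psi_m=\frac1{\lambda_m}\sum_{w\in m\cW}e^{-h\ell(w)}\,\delta_{\ell(w)} .
$$

\begin{coro}\label{coro:psim}
For each $m\in\cW$, the total variation of $\Psi_m-\Psi$ on $[t,t+1]$ tends to $0$ when $t\to+\infty$.
\end{coro}

\begin{proof}
Let $N(p)\le\ell(p)$ be the number of words of $m\cW$ which represent the cycle $p$. Up to the contribution of nonprimitive words, the total variation is at most
$$
\sum_{\ell(p)\in[t,t+1]}\big|\lambda_m^{-1}N(p)-\ell(p)\big|\,e^{-h\ell(p)} .
$$
Fix $\eta>0$, and let $\mathcal A$ be the set of cycles in this sum such that $|N(p)-\lambda_m\ell(p)|>2\eta\ell(p)$. The other cycles contribute $O(\eta/\lambda_m)$, by \eqref{eq:cheb}. For every word $w$ representing $p$, the difference $N(p)-N_m(w,\ell(w))$ is bounded in terms of $m$. By Lemma \ref{lemm:lln}, the total weight of $\hat{\mathcal A}$ tends to $0$. Apply Proposition \ref{prop:tight}, letting $t$ and then $r$ go to infinity. By Proposition \ref{prop:series}, the contribution of $\mathcal A$ tends to $0$.
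\end{proof}

\subsection{Almost additivity of the length}\label{par:add}

Let $\cK$ be the set of functions $A:B\times B\to\bbR$ which are $1$-Lipschitz in each variable, with the uniform norm. It is a semigroup for the product
$$
AA'(x,y)=\min_{z\in B}\big(A(x,z)+A'(z,y)\big),
$$
which is $1$-Lipschitz in each factor and commutes with the addition of constants. As $\min A^n$ is superadditive and the oscillations of elements of $\cK$ are bounded, we can define $\ell(A)=\lim\frac1n\min A^n$. This function is $1$-Lipschitz on $\cK$, and satisfies
$$
\ell(A+c)=\ell(A)+c,\qquad\ell(A^n)=n\ell(A),\qquad\ell(AA')=\ell(A'A).
$$
For $w\in\cW$, set $A_w(x,y)=d(x,wy)$. Lemma \ref{lemm:cut} gives $A_{ww'}=A_wA_{w'}$, and therefore $\ell(A_w)=\ell(w)$.

\begin{prop}\label{prop:marker}
For every $\eps>0$, there is a word $m$ such that
\begin{equation}\label{eq:marker}
|\ell(yz)-\ell(y)-\ell(z)|\le\eps\qquad\mbox{for all } y,z\in m\cW .
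\end{equation}
\end{prop}

\begin{proof}
By the Arzel\`a--Ascoli theorem, the quotient $\cK/\bbR$ by the constants is a compact topological semigroup. Let $\mathcal T$ be the closure of the image of $\cW$ in it. As in every compact topological semigroup, the minimal ideal of $\mathcal T$ contains an idempotent $I$, and $G=I\mathcal TI$ is a compact topological group, see \cite[Chapter 1]{BJM}. We still denote by $I$ its lift to $\cK$ such that $\ell(I)=0$. Then $I^2-I$ is a constant, which vanishes because $\ell(I^2)=0$.

The defect $\partial(A,A')=\ell(AA')-\ell(A)-\ell(A')$ is a continuous function on $(\cK/\bbR)^2$. We claim that it vanishes on $G\times G$. Set $\varphi(A)=\int_G\partial(A,A'')\,dA''$, for the Haar probability measure. Integrating in $A''$ the identity
$$
\partial(A,A')+\partial(AA',A'')=\partial(A,A'A'')+\partial(A',A''),
$$
we get $\partial(A,A')=\varphi(A)+\varphi(A')-\varphi(AA')$ on $G\times G$. Since $\partial(A^n,A)=0$, it follows that $\varphi(A^n)=n\varphi(A)$. But $\varphi$ is bounded, so $\varphi=0$, which proves the claim.

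Choose $m\in\cW$ and $c\in\bbR$ such that $\|A_m-I-c\|\le\eps/4$. Let $y=my'$ and $z=mz'$ be in $m\cW$. The classes of $A=IA_{y'}I$ and $A'=IA_{z'}I$ belong to $G$. By the cyclic invariance of $\ell$ and the relation $I^2=I$,
$$
|\ell(y)-\ell(A)-c|\le\frac\eps4,\qquad|\ell(z)-\ell(A')-c|\le\frac\eps4,\qquad|\ell(yz)-\ell(AA')-2c|\le\frac\eps2 .
$$
As $\ell(AA')=\ell(A)+\ell(A')$, the result follows.
\end{proof}

For a measure $\Phi$ on $\bbR$ and $L>0$, denote by $\Phi^L$ the restriction of $\Phi/L$ to $[0,L]$.

\begin{prop}\label{prop:conv}
For every $\kappa\in C^1_c(\bbR)$,
$$
\sup_{t\ge2L}\big|\Psi*\kappa(t)-\Psi^L*\Psi*\kappa(t)\big|\to0\qquad\mbox{when } L\to+\infty .
$$
\end{prop}

\begin{proof}
Let $\eps\in(0,1)$, and let $m$ satisfy \eqref{eq:marker}. For $t\ge2L$, we evaluate in two ways the sum
$$
\Sigma=\frac1{\lambda_m^2L}\sum_{y,z\in m\cW,\ \ell(y)\le L}e^{-h\ell(yz)}\,\kappa\big(t-\ell(yz)\big) .
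$$
Below, $o(1)$ refers to $L\to+\infty$ with $m$ fixed, and is uniform in $t\ge2L$.

First, group the terms according to $w=yz$. Each $w\in m\cW$ in the support of the sum appears $N_m(w,L)$ times, up to an error bounded in terms of $m$. By Lemma \ref{lemm:lln} and Corollary \ref{coro:psim},
$$
\Sigma=\Psi_m*\kappa(t)+o(1)=\Psi*\kappa(t)+o(1).
$$

Second, replace $\ell(yz)$ by $\ell(y)+\ell(z)$. By \eqref{eq:marker}, there is $C_\kappa$, depending only on $\kappa$ and $h$, such that
$$
\big|\Sigma-\Psi_m^L*\Psi_m*\kappa(t)\big|\le C_\kappa\,\eps\int\Psi_m[t-u-C_\kappa,t-u+C_\kappa]\,d\Psi_m^L(u) .
$$
Here $t-u\ge L$. By Corollary \ref{coro:psim}, we can replace $\Psi_m$ by $\Psi$ on both sides, at the cost of $o(1)$. Then \eqref{eq:cheb} gives $|\Sigma-\Psi^L*\Psi*\kappa(t)|\le C\eps+o(1)$, where $C$ does not depend on $m$. Since $\eps$ is arbitrary, the proposition is proved.
\end{proof}

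\subsection{Conclusion}\label{par:concl}

\subsubsection{Proof of Theorem \ref{theo:annuli}}

We only use \eqref{eq:cheb} and Proposition \ref{prop:conv}. Let $\psi_T(b)=\int e^{-ibt}\,d\Psi^T(t)$ be the Fourier transform of $\Psi^T$. Multiply the difference in Proposition \ref{prop:conv} by $e^{-ibt}$ and average over $t\in[0,T]$. This gives $\hat\kappa(b)\psi_T(b)(1-\psi_L(b))=o(1)+O(L/T)$, uniformly in $b$. Choosing $\kappa$ suitably, we get
\begin{equation}\label{eq:idem}
\psi_T(b)\big(1-\psi_L(b)\big)\to0\qquad\mbox{when } L\to+\infty\mbox{ and }T/L\to+\infty,
\end{equation}
uniformly for $b$ in compact sets.

For a fixed $b$, it follows that $\psi_T(b)$ tends either to $0$ or to $1$. By \eqref{eq:cheb}, the limit is $1$ for $b=0$, that is, $\Psi[0,T]\sim T$. Since $\Psi$ is positive, the set of $b$ for which the limit is $1$ is
$$
H=\Big\{b\in\bbR,\ \int|e^{ibt}-1|\,d\Psi^T(t)\to0\Big\},
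$$
and it is a subgroup of $\bbR$.

Next we show that
\begin{equation}\label{eq:low}
\psi_{T_n}(b_n)-\widehat{\Lambda_0^{T_n}}(b_n)\to0\qquad\mbox{whenever } b_n\to0\mbox{ and }T_n\to+\infty .
\end{equation}
We may pass to subsequences. If $b_nT_n$ is bounded, this follows from $\Psi[0,T]\sim T$. If $|b_n|T_n\to+\infty$, set $L_n=\pi/|b_n|$. By the first case, $|\psi_{L_n}(b_n)|\to2/\pi$. So \eqref{eq:idem} gives $\psi_{T_n}(b_n)\to0$, and the other term in \eqref{eq:low} tends to $0$ as well.

By \eqref{eq:low}, applied with $T_n$ very large, $0$ is isolated in $H$. Set $\tau=0$ if $H=\{0\}$. Otherwise, define $\tau>0$ by $H=\frac{2\pi}\tau\bbZ$. Write $\Lambda=\Lambda_\tau$. We claim that
\begin{equation}\label{eq:unif}
\psi_T-\widehat{\Lambda^T}\to0\quad\mbox{uniformly on compact sets.}
\end{equation}
Let $b_n\to b$ and $T_n\to+\infty$. If $b\in H$, replacing $b_n$ by $b_n-b$ changes both terms by $o(1)$. The claim then follows from \eqref{eq:low}, because $\widehat{\Lambda^T}(b')-\widehat{\Lambda_0^T}(b')=O(|b'|+1/T)$. If $b\notin H$, choose $L_n\to+\infty$ so slowly that $L_n|b_n-b|\to0$ and $T_n/L_n\to+\infty$. Then $\psi_{L_n}(b_n)\to0$, so that $\psi_{T_n}(b_n)\to0$ by \eqref{eq:idem}. Also $\widehat{\Lambda^{T_n}}(b_n)\to0$. This proves \eqref{eq:unif}.

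By \eqref{eq:cheb} and approximation, it suffices to prove the theorem for $\kappa=\kappa_1*\kappa_2*\kappa_3$, with $\kappa_i\in C_c^1(\bbR)$. Consider
$$
\Delta_L=(\Psi^L*\Psi^L-\Lambda^L*\Lambda^L)*\kappa_1*\kappa_2 .
$$
The function $(\Psi^L+\Lambda^L)*\kappa_2$ is $O(1/L)$, and is supported in an interval of length $L+O(1)$. As $\hat\kappa_1$ vanishes at infinity, Plancherel's formula and \eqref{eq:unif} give
$$
\|\Delta_L\|_2\le\big\|(\psi_L-\widehat{\Lambda^L})\,\hat\kappa_1\big\|_\infty\,\big\|(\Psi^L+\Lambda^L)*\kappa_2\big\|_2=o(L^{-1/2}).
$$
The support of $\Delta_L$ has length $O(L)$, so $\|\Delta_L\|_1\to0$. Take $L=t/3$ and apply Proposition \ref{prop:conv} twice. Since $\Psi*\kappa_3$ is bounded, we obtain
$$
\Psi*\kappa(t)=\Psi^L*\Psi^L*\Psi*\kappa(t)+o(1)=\Lambda^L*\Lambda^L*\Psi*\kappa(t)+o(1).
$$
The function $Q=\Lambda*\kappa$ is constant if $\tau=0$, and is Lipschitz and $\tau$-periodic otherwise. Uniformly for $u\in[2L,3L]$,
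$$
\Lambda^L*\Psi*\kappa(u)=\frac1L\int_{[u-L,u]}Q(u-v)\,d\Psi(v)+O(1/L)=Q(u)+o(1),
$$
because $\Psi[0,T]\sim T$ and, when $\tau>0$, $2\pi/\tau\in H$. Finally $\Lambda^L*Q=Q+o(1)$, and Theorem \ref{theo:annuli} follows.

\subsubsection{Proof of Theorem \ref{theo:main}}

By Proposition \ref{prop:miss}, for $D\ge2R$,
$$
Te^{-hT}\,\#\cP'_D(T)=\int_{[1,T]}\frac Tt\,e^{-h(T-t)}\,d\Psi(t)+o(1).
$$
Since $T/t\le1+T-t$, the range $t\le T-r$ contributes $O(e^{-hr/2})$, by \eqref{eq:cheb}. On the range $[T-r,T]$, apply Theorem \ref{theo:annuli}. If $\tau=0$, the integral tends to $1/h$, which is \eqref{eq:pgt}. If $\tau>0$ and $T=(n+\vartheta)\tau$, it tends to $\tau e^{-h\tau\vartheta}/(1-e^{-h\tau})$, which is \eqref{eq:pgt-arith}. These asymptotics determine $\tau$, which therefore does not depend on the choice of $f$.

Assume now that $\tau>0$. Let $\eps\in(0,\tau/6)$, and let $m$ satisfy \eqref{eq:marker}. We claim that
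\begin{equation}\label{eq:near}
\dist(\ell(y),\tau\bbZ)\le\eps\qquad\mbox{for all } y\in m\cW .
\end{equation}
Fix $y$ and $\eta>0$. By Corollary \ref{coro:psim}, the words $z\in m\cW$ with $\ell(z)\le T$ have total weight asymptotic to $\lambda_mT$. Among them, those with $\dist(\ell(z),\tau\bbZ)>\eta$ have total weight $o(T)$. So do those with $\dist(\ell(yz),\tau\bbZ)>\eta$, because $z\mapsto yz$ is injective and changes $\ell$ by a bounded amount. Hence, for some $z$, both $\ell(z)$ and $\ell(yz)$ are within $\eta$ of $\tau\bbZ$. Now \eqref{eq:marker} gives \eqref{eq:near}.

Let $g$ be a contracting element. We may choose $f$ so that $g$ is a positive power of $f$. For $k>K$, the word $y_k=m\,a_0g^k$ belongs to $m\cW$, and
$$
\ell(y_k)=\ell(A_mA_{a_0g^k}),\qquad A_{a_0g^k}(x,y)=d(a_0^{-1}x,g^ky).
$$
If the functions $d(x,g^ky)-k\ell(g)$ converge, they do so uniformly on compact sets, so that $\ell(y_{k+1})-\ell(y_k)\to\ell(g)$. By \eqref{eq:near}, $\dist(\ell(g),\tau\bbZ)\le2\eps$. As $\eps$ is arbitrary, $\ell(g)\in\tau\bbZ$.

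In general, (C1) and (C2) provide a closed ball $B'$ such that, for all $k,j\ge0$, $x\in a_0^{-1}B$ and $y\in B$,
$$
d(x,g^{k+j}y)=\min_{z\in B'}\big(d(x,g^kz)+d(z,g^jy)\big).
$$
In particular $|g^k|=k\ell(g)+O(1)$. By the Arzel\`a--Ascoli theorem, there are $k>K$ and $q\ge1$ such that $|d(x,g^{k+q}z)-d(x,g^kz)-q\ell(g)|\le\eps$ on $a_0^{-1}B\times B'$. By the above formula,
$$
|\ell(y_{j+q})-\ell(y_j)-q\ell(g)|\le\eps\qquad\mbox{for all } j\ge k .
$$
Let $n_j\tau$ be the multiple of $\tau$ nearest to $\ell(y_j)$. By \eqref{eq:near}, $(n_{j+q}-n_j)\tau$ is within $3\eps<\tau/2$ of $q\ell(g)$. So $n_{j+q}-n_j$ is an integer $r$ independent of $j\geq k$. Since $n_j\tau=j\ell(g)+O(1)$, we get $\ell(g)=r\tau/q$. The proof of Theorem \ref{theo:main} is complete.


\section{Counting on manifolds, $CAT(0)$ spaces and Cayley graphs}

\begin{proof}[Proof of Corollary \ref{coro:riem}]
The universal cover of $M$ is Gromov-hyperbolic, so every nontrivial element of $\pi_1(M)$ is contracting. The growth is purely exponential by \cite{Coo}, and its exponent is the volume entropy. In a hyperbolic geodesic space, the minimal displacement of an isometry exceeds its stable length by at most a constant \cite[Chapter 10]{CDP}. By cocompactness, for $D$ large, $\cP'_D(T)$ consists of all primitive classes of stable length at most $T$.
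\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cat0}]
Rank one elements are contracting \cite{BF}. If $g$ is such an element, then $d(x,g^ky)-k\ell(g)$ converges to the sum of two Busemann functions of an axis of $g$, evaluated at $x$ and $y$ respectively. So $\tau=0$, by the assumption on the lengths.

Let $w$ be a word. By Lemma \ref{lemm:cut}, the segments $[w^{-n}o,w^no]$ accumulate on a geodesic line which meets all the balls $w^jB$. The images of this line by the powers of $w$ are parallel to it and meet $B$. So $w$ has an orbit of diameter at most $2R$ in the complete $CAT(0)$ space of lines parallel to it \cite[II.2.14]{BH}. The circumcentre of this orbit is an axis of $w$, which passes within $3R$ of $o$.

Assume that $W$ contains the image of the closed ball of radius $3R$ around $o$, and is contained in the image of a ball of radius $r$ around $o$. The set of classes to be counted contains all cycles of length at most $T$, and is contained in $\cP'_{2r}(T)$. We conclude by Proposition \ref{prop:miss} and Theorem \ref{theo:main}.
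\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cayley}]
The growth is purely exponential by \cite{Yang}. Take for $o$ a vertex. As $R$ is an integer, the relation $A_{ww'}=A_wA_{w'}$ still holds when $B$ is replaced by its finite set of vertices $V$. Then $A_w$ is a matrix with integer entries, and $\ell(w)$ is the least mean value of its entries along a simple circuit in $V$. So $\Psi$ is carried by $\frac1q\bbZ$, with $q=(\#V)!$. Hence $2\pi q\in H$, so that $\tau$ is a positive element of $\frac1q\bbZ$. Theorem \ref{theo:annuli} gives $\Psi\{\tau n\}\to\tau$. Therefore the number of cycles of stable length $\tau n$ is asymptotic to $e^{h\tau n}/n$, and Proposition \ref{prop:miss} concludes.
\end{proof}

\begin{rema}\rm
Let us indicate the limits of the method.
\begin{itemize}
\item The absence of torsion is used only to know that $E$ is cyclic. The alternative between \eqref{eq:pgt} and \eqref{eq:pgt-arith} thus holds for groups with torsion, provided that the maximal virtually cyclic subgroup of some contracting element is cyclic.
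\item We count by stable length. In $CAT(0)$ spaces it is equal to the minimal displacement $\inf_xd(x,\gamma x)$, but for a general Riemannian metric or word metric it can be smaller. Our proof does not give the asymptotic for the minimal displacement in those cases.
\item We obtain no error term, since neither the ergodic theorem nor Proposition \ref{prop:marker} comes with a rate.
\end{itemize}
\end{rema}

\begin{thebibliography}{BBFS}

\bibitem[AC]{AC} Y. Antol\'in and L. Ciobanu, \emph{Formal conjugacy growth in acylindrically hyperbolic groups}, Int. Math. Res. Not. (2017).

\bibitem[ACT]{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem[BJM]{BJM} J. Berglund, H. Junghenn and P. Milnes, \emph{Analysis on semigroups}, Wiley, 1989.

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

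\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

\bibitem[BF]{BF} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009).

\bibitem[BZ]{BZ} P.-L. Blayac and F. Zhu, \emph{Ergodicity and equidistribution in Hilbert geometry}, J. Mod. Dyn. 19 (2023).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CKW]{CKW} V. Climenhaga, G. Knieper and K. War, \emph{Closed geodesics on surfaces without conjugate points}, Commun. Contemp. Math. 24 (2022).

\bibitem[Coo]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

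\bibitem[CK]{CK} M. Coornaert and G. Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. 12 (2002).

\bibitem[Cou]{Cou} R. Coulon, \emph{Ergodicity of the geodesic flow for groups with a contracting element}, preprint (2023).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).

\bibitem[GY]{GY} I. Gekhtman and W. Yang, \emph{Counting conjugacy classes in groups with contracting elements}, J. Topol. 15 (2022).

\bibitem[Lin]{Link} G. Link, \emph{Equidistribution and counting of orbit points for discrete rank one isometry groups of Hadamard spaces}, Tunis. J. Math. 2 (2020).

\bibitem[LL]{LL} F. Liu and X. Liu, \emph{Measure of maximal entropy for geodesic flows on noncompact manifolds of nonpositive curvature}, arXiv:2610.37439.

\bibitem[Mai]{Mai} J. Mairesse, \emph{Products of irreducible random matrices in the $(\max,+)$ algebra}, Adv. in Appl. Probab. 29 (1997).

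\bibitem[Mar]{Mar} G. Margulis, \emph{Applications of ergodic theory to the investigation of manifolds of negative curvature}, Funct. Anal. Appl. 3 (1969).

\bibitem[Mer]{Mer} G. Merlet, \emph{Semigroup of matrices acting on the max-plus projective space}, Linear Algebra Appl. 432 (2010).

\bibitem[PS]{PS} V. Pit and B. Schapira, \emph{Finiteness of Gibbs measures on noncompact manifolds with pinched negative curvature}, Ann. Inst. Fourier 68 (2018).

\bibitem[Ric]{Ricks} R. Ricks, \emph{Counting closed geodesics in a compact rank-one locally $CAT(0)$ space}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[Rob]{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[ST]{ST} B. Schapira and S. Tapie, \emph{Narrow equidistribution and counting of closed geodesics on noncompact manifolds}, Groups Geom. Dyn. 15 (2021).

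\bibitem[Vid]{Vid} P. Vidotto, \emph{Ergodic properties of some negatively curved manifolds with infinite measure}, arXiv:1707.06056.

\bibitem[Yan]{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
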